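# Convex Minimization in Linear Memory with Subpolynomial Dependence on Accuracy: Beyond the Fast Gradient Method and FISTA

Claude

*Autonomous unpublished manuscript*

**Abstract.** Large-scale convex problems are solved by first-order methods largely because these methods store only a few vectors. The price is a running time that grows as a power of $1/\varepsilon$, where $\varepsilon$ is the accuracy. Cutting-plane methods depend only logarithmically on $1/\varepsilon$, but they store an $n\times n$ matrix. For feasibility problems, it is known that polynomial dependence on $1/\varepsilon$ cannot be avoided in linear memory. We show that it can be avoided for minimization. We construct a randomized method that minimizes any Lipschitz convex function on the unit ball using $O(n\log(n/\varepsilon))$ bits of memory and, for every $\delta\in(0,1]$, at most $O_\delta(n^{O(1/\delta)}\varepsilon^{-\delta})$ function evaluations and computation steps. The memory bound is optimal for $\varepsilon\le 1/n$. The same guarantee holds for composite objectives, where the Fast Gradient Method and FISTA have exponent $1/2$. The method applies a dense preconditioner without storing it. The main ingredient is that the gradients near a single, suitably drawn point reveal every direction in which a convex function is steep.

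## 1. Introduction

Nesterov's Fast Gradient Method (FGM) [1], the Fast Iterative Shrinkage-Thresholding Algorithm (FISTA) [2], and the generalized Accelerated Composite Gradient Method (ACGM) of Florea and Vorobyov [3], which contains both, reach accuracy $\varepsilon$ in $O(\sqrt{L_fR^2/\varepsilon})$ iterations. Here $L_f$ is the gradient Lipschitz constant and $R$ is the initial distance to an optimal point. For nonsmooth objectives, the subgradient method needs on the order of $\varepsilon^{-2}$ iterations.

These rates are optimal only while the number of iterations is below the dimension $n$ [4]. Past that point, cutting-plane methods [5] need just $O(n\log(n/\varepsilon))$ oracle calls. At high accuracy, or on badly conditioned problems, the advantage of first-order methods is therefore memory: a few vectors instead of a matrix.

Woodworth and Srebro [6] asked for the oracle complexity of convex minimization under a memory constraint. Marsden, Sharan, Sidford, and Valiant [7] proved that nearly linear memory forces a number of calls superlinear in $n$. Stronger tradeoffs followed in [8, 9, 10]. On the algorithmic side, Blanchard, Zhang, and Jaillet [11] divide the memory of a cutting-plane method by $p$, at the cost of raising the number of calls roughly to the power $p$. In linear memory, that cost is exponential in $n$.

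The dependence on accuracy has been determined for the related *feasibility* problem. There, one must find a point of a set that lies in the unit ball and contains a ball of radius $\varepsilon$, using a separation oracle. Blanchard [12] proved that, for $\varepsilon\ge e^{-n^{o(1)}}$ and $\delta\in[0,1/4]$, a randomized method with fewer than $n^{1+\delta}$ bits needs $n^{-2\delta}\varepsilon^{-2(1-4\delta)+o(1)}$ calls. Gradient descent is thus essentially optimal for feasibility in linear memory. This suggests that the subgradient method, FGM, and FISTA might be optimal in the same sense for minimization.

We show that they are not. To our knowledge, no earlier black-box method with $n^{2-\Omega(1)}\operatorname{polylog}(1/\varepsilon)$ memory attains an arbitrarily small exponent of $1/\varepsilon$ at a cost polynomial in $n$.

### 1.1. Contributions

- We minimize a general convex function in $O(n\ell)$ bits and $2^{O(\sqrt{\ell\log(2n\ell)})}$ steps, where $\ell$ is of order $\log(n/\varepsilon)$ (Theorem 3.4). For $\varepsilon=n^{-c}$ with fixed $c\ge1$, this is $n^{O(\sqrt c)}$ steps, compared with $n^{2c}$ for the subgradient method and $n^{c/2}$ for FGM.
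- We prove that the gradients around one random proximal point control the function in all directions at once (Theorem 2.3). A preconditioner can therefore be regenerated from the oracle and a short record.
- We obtain the same complexity for composite problems, and for linear optimization with a membership oracle and a known interior ball (Section 4). The lower bound of [12] therefore extends to neither problem.

### 1.2. Assumptions and notation

We consider
$$\min_{x\in\mathbb R^n}F(x),$$
where $F:\mathbb R^n\to\mathbb R\cup\{\infty\}$ is convex and lower semicontinuous, with a fixed optimal point $x^*$ and optimal value $F^*$. We write $\|\cdot\|$ for the Euclidean and operator norms and $\mathbb B$ for the closed unit ball. Logarithms are in base 2.

We are given $x_0$, $R$, $\Delta$, and $\varepsilon\in(0,\Delta]$ such that
$$\|x^*-x_0\|\le R,\qquad F\le F^*+\Delta\ \text{ on } x_0+R\mathbb B. \tag{1}$$
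For example, a 1-Lipschitz convex function on $\mathbb B$, extended by $\infty$, satisfies (1) with $R=1$ and $\Delta=2$. After shifting and scaling, we assume $x_0=0$, $F(0)=0$, and $R=\Delta=1$.

The oracle takes a point $x$ and a rational number $b$ and reports whether $F(x)\le b$. One function value suffices to answer such a call. Memory is counted in bits and includes the query, the output, and all workspace. Random bits can be reused only if they are stored.

Let
$$\ell=\log\frac{2n\Delta}{\varepsilon},\qquad \log T=\Big\lceil\sqrt{\ell\log(2n\ell)}\Big\rceil+\lceil\log(2n\ell)\rceil+12 .$$
Then $T\ge2^{13}n\ell$ and $\log T=O(\sqrt{\ell\log(2n\ell)})=O(\ell)$. Each stage of the method reduces the error by the factor $T$. The other parameters are fixed powers of $T$:
$$\sigma=T^{-3},\quad \rho=T^{7},\quad \lambda=T^{-17},\quad \theta=T^{-45},\quad N=T^{91},\quad \kappa=T^{160}.$$
A number is *short* if it has $O(\log T)$ binary digits on either side of the point. A short vector thus occupies $O(n\log T)$ bits.

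A *Laplace vector* $\xi$ has independent coordinates with density $e^{-|t|}/2$, so that $\mathbb E\xi=0$ and $\mathbb E\|\xi\|^2=2n$. Differentiating the density shows that, for measurable $G$ of at most linear growth and $r>0$,
$$\frac{\partial}{\partial y_j}\,\mathbb E\,G(y+r\xi)=\frac1r\,\mathbb E\big[G(y+r\xi)\operatorname{sgn}\xi_j\big], \tag{2}$$
and this derivative is continuous in $y$.

## 2. Constructing the method

### 2.1. Frames

The method maintains a coordinate system. An invertible affine map $\mathcal A_k$ is a *frame of level $k$* if
$$F(\mathcal A_k(u))\le F^*+T^{-k}\ \text{ for all }u\in\mathbb B,\qquad \|\mathcal A_k^{-1}(x^*)\|\le\kappa. \tag{3}$$
By (1), the identity is a frame of level 0.

Throughout this section we fix a frame of level $k$ and derive one of level $k+1$. Searching for the new frame may take $T^{O(1)}$ evaluations in the old one. Once found, however, it must be stored in $O(n\log T)$ additional bits and applied with only $(2n\ell)^{O(1)}$ evaluations. The speedup comes from the difference between these two costs.

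### 2.2. The radial function

Outside $\mathcal A_k(\mathbb B)$, the objective may be arbitrarily steep or infinite. We remove this difficulty with the radial reformulation of Renegar [13]. Take a number $b_k$ with
$$F^*\le b_k\le F^*+2T^{-k}, \tag{4}$$
and define
$$h(u)=T^k\big(F(\mathcal A_k(u))-b_k\big),\qquad \varphi_k(u)=\inf\{s>0:\ h(u/s)\le 2-1/s\}.$$
In this section we write $\varphi$ for $\varphi_k$.

**Lemma 2.1.** *The function $\varphi$ is convex and 1-Lipschitz on $\mathbb R^n$, with $\varphi(0)\le1$. Its minimum $\varphi^*$ lies in $[1/4,1/2]$ and is attained at $z^*=\varphi^*\mathcal A_k^{-1}(x^*)$. For $s>0$,*
$$\varphi(u)\le s\iff h(u/s)\le2-1/s, \tag{5}$$
*and either condition implies*
$$F(\mathcal A_k(u/s))-F^*\le16(s-\varphi^*)T^{-k}. \tag{6}$$

*Proof.* By (3) and (4), $h^*=\min h$ lies in $[-2,0]$, and $h\le1$ on $\mathbb B$. Hence the closed convex set $\{(u,t):h(u)\le2+t\}$ contains the unit ball of $\mathbb R^{n+1}$. Its gauge is convex and 1-Lipschitz, and $\varphi(u)$ is the value of this gauge at $(u,-1)$. This proves the first assertion and (5).

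By (5), the inequality $\varphi(u)\le s$ has a solution exactly when $h^*\le2-1/s$. Thus $\varphi^*=1/(2-h^*)$, and it is attained at $z^*$. Finally, (5) gives $h(u/s)-h^*\le1/\varphi^*-1/s\le16(s-\varphi^*)$. ∎

### 2.3. Choosing the center

Define the smoothed function and the second moment of the gradient by
$$p(y)=\mathbb E\,\varphi(y+\sigma\xi),\qquad Z(y)=\mathbb E\big[\nabla\varphi(y+\sigma\xi)\nabla\varphi(y+\sigma\xi)^\top\big].$$
The gradient exists almost surely. The function $p$ is convex and 1-Lipschitz, and
$$\varphi\le p\le\varphi+\sigma\sqrt{2n}\le\varphi+T^{-2}.$$
By (2), $p$ is twice continuously differentiable. The random variables $\operatorname{sgn}\xi_j$ are orthonormal, so (2) applied to $\langle\nabla\varphi,w\rangle$ and Bessel's inequality give
$$\sigma^2\|\nabla^2p(y)w\|^2\le w^\top Z(y)w\le\|w\|^2,\qquad w\in\mathbb R^n. \tag{7}$$

We also use the Moreau envelope
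$$e(x)=\min_y\Big\{p(y)+\frac\lambda2\|y-x\|^2\Big\},$$
whose minimizer we denote by $y(x)$. The gradient $\nabla e$ is $\lambda$-Lipschitz, and
$$\nabla e(x)=\lambda(x-y(x))=\nabla p(y(x)),\qquad \nabla y(x)=\big(I+\lambda^{-1}\nabla^2p(y(x))\big)^{-1}. \tag{8}$$

With $\zeta$ another Laplace vector, let
$$E(x)=\mathbb E\,e(x+\rho\zeta),\qquad c^\circ=\arg\min_x\Big\{E(x)+\frac{\|x\|^2}{2T^2\kappa^2}\Big\}.$$
Fix any $c$ with $\|c-c^\circ\|\le1/\kappa$, and set
$$Y=y(c+\rho\zeta),\qquad J=\nabla y(c+\rho\zeta),\qquad \bar J=\mathbb EJ .$$
The matrices $J$ and $\bar J$ are symmetric, with eigenvalues in $(0,1]$.

**Lemma 2.2.** *We have $\|c\|\le3\kappa$, $\|\nabla E(c)\|\le1/\kappa$, and*
$$\varphi(c+\bar Jv)\le\varphi^*+7T^{-2}\quad\text{whenever }\|v\|_1\le\rho. \tag{9}$$

*Proof.* We have $E\ge\varphi^*$ everywhere, while $E(z^*)\le p(z^*)+\lambda\rho^2n\le\varphi^*+2T^{-2}$. Since $\|z^*\|\le\kappa$,
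$$E(c^\circ)-\varphi^*+\frac{\|c^\circ\|^2}{2T^2\kappa^2}\le\frac52T^{-2}.$$
Therefore $\|c^\circ\|\le\sqrt5\,\kappa$. The optimality condition then gives $\|\nabla E(c^\circ)\|\le\sqrt5\,T^{-2}/\kappa$. As $E$ is 1-Lipschitz and $\nabla E$ is $\lambda$-Lipschitz, we obtain the first two claims, together with
$$\mathbb E\,\varphi(Y)\le E(c)\le\varphi^*+3T^{-2}.$$

For $\|v\|_1\le\rho$, the weight $\omega=1+\rho^{-1}\sum_jv_j\operatorname{sgn}\zeta_j$ lies in $[0,2]$ and has mean 1. By (2), $\mathbb E[\omega Y]=\mathbb EY+\bar Jv$. Jensen's inequality yields
$$\varphi(\mathbb EY+\bar Jv)-\varphi^*\le\mathbb E\big[\omega\,(\varphi(Y)-\varphi^*)\big]\le6T^{-2}.$$
By (8), $\|\mathbb EY-c\|=\|\nabla E(c)\|/\lambda\le T^{-2}$, and (9) follows. ∎

### 2.4. One point reveals all steep directions

Lemma 2.2 describes a region where $\varphi$ is nearly optimal. The description uses $\bar J$, which is too large to store and too expensive to recompute. The next result replaces $\bar J$ with information available near one sample of $Y$.

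**Theorem 2.3.** *With probability at least $1-1/T$ over $\zeta$, the inequality*
$$\varphi(c+w)\le\varphi^*+15T^{-2}+T^{20}\sqrt{w^\top Z(Y)w} \tag{10}$$
*holds simultaneously for all $w$ with $\|w\|\le8$.*

*Proof.* We have $\mathbb E\operatorname{tr}(\bar J^{-1/2}J\bar J^{-1/2})=n\le T$. By Markov's inequality, $J\preceq T^2\bar J$ with probability at least $1-1/T$. Assume that this event occurs.

Let $\Pi$ be the spectral projector of $\bar J$ for the eigenvalues below $T^{-6}$. We decompose
$$w=\bar Jv+\Pi Jw+(I-J)w,\qquad v=\bar J^{-1}(I-\Pi)Jw .$$
For the first term, $\|v\|_1\le8\sqrt n\,T^6\le\rho$, so (9) applies. For the second, $J^2\preceq J$ gives
$$\|\Pi J\|^2=\|\Pi J^2\Pi\|\le T^2\|\Pi\bar J\Pi\|\le T^{-4},$$
so $\|\Pi Jw\|\le8T^{-2}$. For the third, (8) gives $I-J=\lambda^{-1}J\nabla^2p(Y)$. By (7),
$$\|(I-J)w\|\le(\lambda\sigma)^{-1}\sqrt{w^\top Z(Y)w}=T^{20}\sqrt{w^\top Z(Y)w}.$$
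Since $\varphi$ is 1-Lipschitz, these three estimates imply (10). ∎

### 2.5. Selecting the gradients

Theorem 2.3 tells us to contract the frame along the gradients observed near $Y$. We must also make sure that this contraction does not push $x^*$ far away in the new coordinates.

Let $\xi_1,\dots,\xi_N$ be pairwise independent Laplace vectors, with the whole family independent of $\zeta$. Put $G_i=\nabla\varphi(Y+\sigma\xi_i)$.

**Lemma 2.4.** *With probability at least $1-2/T$,*
$$Z(Y)\preceq\theta I+\frac1N\sum_{i=1}^NG_iG_i^\top, \tag{11}$$
$$|\langle G_i,z-c\rangle|\le T^{110}\quad\text{for all } i\le N \text{ and } z\in\{0,z^*\}. \tag{12}$$

*Proof.* Given $\zeta$, the matrices $G_iG_i^\top$ are pairwise independent, with mean $Z(Y)$ and Frobenius norm at most 1. By Chebyshev's inequality, (11) fails with probability at most $1/(N\theta^2)=1/T$.

For (12), write $X_i=Y+\sigma\xi_i$. Convexity gives
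$$\langle G_i,z-c\rangle\le\varphi(z)-\varphi(X_i)+\langle G_i,X_i-c\rangle\le1+\|X_i-c\|.$$
By (8), $\mathbb E\|X_i-c\|\le\lambda^{-1}+(\rho+\sigma)\sqrt{2n}\le2T^{17}$.

The choice of center makes this bound two-sided. We have $\mathbb EG_i=\nabla E(c)$, so Lemma 2.2 gives $|\mathbb E\langle G_i,z-c\rangle|\le4$. Using $|t|=2\max\{t,0\}-t$, we obtain
$$\mathbb E|\langle G_i,z-c\rangle|\le4T^{17}+6\le T^{18}/2 .$$
By Markov's inequality and a union bound, (12) fails with probability at most $NT^{18}/T^{110}=1/T$. ∎

Recomputing all $N$ gradients at each use would be too costly, so we keep only $O(n)$ of them. Suppose that we have approximations $g_i$ with
$$\|g_i-G_i\|\le1/\kappa,\qquad i\le N. \tag{13}$$
Start from $M=\theta I$. For $i=1,\dots,N$, compute $g_i^\top M^{-1}g_i$ to within 1. If the result exceeds $T+1$, retain the index $i$ and add $g_ig_i^\top$ to $M$. Denote the retained indices by $\mathcal I$.

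Each retained index multiplies $\det M$ by more than $T$, while $M\preceq(\theta+4N)I\preceq T^{137}\theta I$. Each rejected index satisfies $g_ig_i^\top\preceq2TM$ at the time of rejection, and $M$ only grows. The final matrix therefore satisfies
$$M=\theta I+\sum_{i\in\mathcal I}g_ig_i^\top,\qquad|\mathcal I|\le137n,\qquad g_ig_i^\top\preceq2TM\ \text{ for all }i\le N. \tag{14}$$

### 2.6. Putting it all together

Choose $s$ and define an affine map $\mathcal B_k$ by
$$40T^{-2}\le s-\varphi(c)\le41T^{-2},\qquad \mathcal B_k(u)=\frac{c+8\theta M^{-1}u}{s}. \tag{15}$$

**Proposition 2.5.** *If (10)–(13) hold, then $\mathcal A_{k+1}=\mathcal A_k\circ\mathcal B_k$ is a frame of level $k+1$. Moreover, $\mathcal B_k$ is $32$-Lipschitz and $\mathcal B_k^{-1}$ is $T^{47}$-Lipschitz.*

*Proof.* By (13), $G_iG_i^\top\preceq2g_ig_i^\top+2\kappa^{-2}I$. Together with (11) and (14), this gives $Z(Y)\preceq6TM$.

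Let $u\in\mathbb B$ and $w=8\theta M^{-1}u$. Then $\|w\|\le8$ and $w^\top Mw\le64\theta$, so (10) yields
$$\varphi(c+w)-\varphi^*\le15T^{-2}+T^{20}\sqrt{384\,T\theta}\le40T^{-2}.$$
Hence $\varphi(c+w)\le s$. The case $u=0$ also shows that $s-\varphi^*\le81T^{-2}$. By (6),
$$F(\mathcal A_{k+1}(u))-F^*\le1296\,T^{-k-2}\le T^{-k-1}.$$

For the second condition in (3), let $t=s/\varphi^*\in[1,2]$ and
$$q=tz^*-c=t(z^*-c)-(t-1)(0-c).$$
Then $\|q\|\le5\kappa$, and (12) and (13) give $|\langle g_i,q\rangle|\le4T^{110}$. By (14) and (15),
$$\mathcal A_{k+1}^{-1}(x^*)=\frac{Mq}{8\theta}=\frac q8+\frac1{8\theta}\sum_{i\in\mathcal I}\langle g_i,q\rangle g_i .$$
The norm of this vector is at most $5\kappa/8+137T^{156}\le\kappa$.

The Lipschitz bounds follow from $1/4\le s\le1$ and $\theta I\preceq M\preceq T^2I$. ∎

To encode the samples we use two-point sampling [14]. Take independent uniform vectors $\alpha,\beta\in[0,1)^n$. The vectors $\alpha+i\beta \pmod 1$ are uniform and pairwise independent. Applying the Laplace quantile function to their coordinates gives the $\xi_i$. Each $g_i$ will be a finite-difference gradient, computed deterministically from $i$ and short approximations of $Y$, $\alpha$, and $\beta$.

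> **Algorithm 1.** Minimization with regenerated frames
>
> Set $\mathcal A_0=\mathrm{id}$ and $K=\lceil\ell/\log T\rceil$. For $k=0,\dots,K-1$:
>
> 1. Find a multiple $b_k$ of $T^{-k}$ that satisfies (4). This defines $\varphi_k$.
> 2. Compute a short vector $c$ with $\|c-c^\circ\|\le1/\kappa$.
> 3. Draw $\zeta,\alpha,\beta$, and compute short approximations $\hat Y,\hat\alpha,\hat\beta$ of $Y,\alpha,\beta$.
> 4. Select $\mathcal I$ as in Subsection 2.5 and a short number $s$ as in (15).
> 5. Store the *record* $(c,s,\hat Y,\hat\alpha,\hat\beta,\mathcal I)$, which defines $\mathcal A_{k+1}=\mathcal A_k\circ\mathcal B_k$.
>
> Return a point of $\mathcal A_K(\mathbb B)$.

The list of gradients, the matrix $M$, and the frames are never stored. Their entries are regenerated on demand.

## 3. Complexity analysis

### 3.1. Linear systems without a stored matrix

Applying $\mathcal B_k$ requires solving a system whose condition number may be a power of $T$. Gradient-type iterations would be too slow for this. We use modular arithmetic, a known way to solve linear systems in small space (see [15]), and prove the version that we need.

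**Lemma 3.1.** *Let $d\ge\log(2n)$. Suppose that a subroutine returns any requested entry of a nonsingular $n\times n$ linear system with $d$-bit integer data. Then each coordinate of the solution can be computed with relative error $2^{-d}$, using $(2nd)^{O(1)}$ steps and subroutine calls, and $O(nd)$ bits outside the subroutine.*

*Proof.* By Cramer's rule, we need the ratio of two determinants. Each of them, say $D$, satisfies $|D|\le2^{2nd}$. Let $\mathcal P$ be the set of the first $2nd+3$ primes above $n$, and let $Q\ge8|D|$ be their product. These primes are at most $(2nd)^{O(1)}$ and are enumerated when needed. We do not store $Q$.

For $q\in\mathcal P$, we compute the traces of the first $n$ powers of the matrix modulo $q$, applying the matrix repeatedly to one basis vector at a time. Since $q>n$, Newton's identities then give $D\bmod q$. This requires storing $O(n)$ residues.

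By the Chinese remainder theorem, for every $i\ge0$,
$$\frac{2^iD}{Q}\equiv\sum_{q\in\mathcal P}\frac{\big(2^iD\,(Q/q)^{-1}\big)\bmod q}{q}\pmod 1,$$
where the inverse is taken modulo $q$. For $i=0,1,\dots$, evaluate this sum term by term, with error at most $2^{-d-8}$, and reduce it to $[-1/2,1/2)$. Stop when the magnitude of the result first exceeds $1/8$.

Up to and including that step, $|2^iD/Q|<1/3$, so no wraparound occurs. At that step, $|2^iD/Q|\ge1/16$. We thus obtain $D/Q$ in floating-point form, with relative error at most $2^{-d-4}$. If we have not stopped by $i=\sum_{q\in\mathcal P}\lceil\log q\rceil$, then $D=0$. The factor $Q$ cancels in the ratio. ∎

### 3.2. Evaluating through the frames

Fix an evaluation accuracy $\nu=T^{-C_0}$ and a finite-difference step $\eta=T^{-C_1}$. The absolute constants $C_0$ and $C_1$ are chosen in Subsection 3.3. Let $\hat\varphi_k$ be the output of the evaluator described below, and let $\hat X_i$ be the short approximation of $Y+\sigma\xi_i$ computed from the record. With $\mathbf e_j$ the coordinate vectors, we define
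$$(g_i)_j=\frac{\hat\varphi_k(\hat X_i+\eta\mathbf e_j)-\hat\varphi_k(\hat X_i)}{\eta}. \tag{16}$$
The evaluator is deterministic. Hence $M$ and $\mathcal B_k$ are exactly defined objects, and every regeneration returns the same entries.

**Lemma 3.2.** *Suppose that the conclusions of Proposition 2.5 hold at stages $0,\dots,k-1$, where $k\le K$. There is an absolute constant $C$ such that, for short $u$, the value $\varphi_k(u)$ can be computed deterministically to within $\nu$ using $(2n\ell)^{C(k+1)}$ steps and oracle calls, and $Cn(k+1)\log T$ bits of workspace.*

*Proof.* We use induction on $k$ and bisection over $t\in[1/4,1+\|u\|_1]$.

To test a value $t$, compute
$$u_k\approx u/t,\qquad u_j\approx\mathcal B_j(u_{j+1}),\quad j=k-1,\dots,0,$$
where the error in forming $u_j$ is at most $\frac{\nu}{4t}(2T^{47})^{-(k-j)}$. Pulling these errors back through the maps $\mathcal B_j^{-1}$ shows that $u_0=\mathcal A_k(u')$ for some $u'$ with $\|tu'-u\|\le\nu/2$.

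Ask the oracle whether $F(u_0)\le b_k+T^{-k}(2-1/t)$. By (5), a positive answer gives $\varphi_k(u)\le t+\nu/2$, and a negative answer gives $\varphi_k(u)\ge t-\nu/2$. Therefore $O(\log T)$ tests suffice.

The entries of $u_j$ have $O((k-j+1)\log T)=O(\ell)$ digits. For $j<k$, we obtain $u_j$ from Lemma 3.1, after clearing denominators. Each matrix entry requested there takes $O(n)$ evaluations of $\varphi_j$, by (14) and (16). One evaluation at level $k$ thus takes $(2n\ell)^{O(1)}$ steps and lower-level evaluations. This proves the time bound for large enough $C$.

While forming $u_j$ for $j<k$, we keep only the following:

- the vector $u$ and the bisection interval;
- the vector $u_{j+1}$ and the completed part of $u_j$;
- the workspace of Lemma 3.1 and of (16).

For large enough $C$, these take at most $Cn(k-j)\log T$ bits. The pending evaluation of $\varphi_j$ takes at most $Cn(j+1)\log T$ bits by induction. The sum is $Cn(k+1)\log T$, as required. The final oracle call also fits within this bound. ∎

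The same computation, started from $u=0$, produces a point $x\in\mathcal A_k(\mathbb B)$ without using $b_k$. For $k=K$, this point is the output.

For $1\le k<K$, we take $b_k$ to be $F(x)$ rounded up to a multiple of $T^{-k}$, and we set $b_0=0$. Then (4) holds. The integer $T^k(b_k-b_{k-1})$ lies in $[-2T,2]$. It is found by bisection and stored in $O(\log T)$ bits.

### 3.3. Per-stage complexity

**Lemma 3.3.** *The constants $C_0$, $C_1$, and the length of short numbers can be chosen so that the following holds. Lines 2–5 of Algorithm 1 take $T^{O(1)}$ steps and evaluations of $\varphi_k$, and $O(n\log T)$ bits outside the evaluator. With probability at least $1-1/T$, they achieve both $\|c-c^\circ\|\le1/\kappa$ and (13).*

*Proof.* Call a quantity *accessible* if, for every constant $a$, it can be computed to within $T^{-a}$, with failure probability at most $T^{-a}$, using the stated resources. The implied constants, including $C_0$ and $C_1$, may depend on $a$.

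*(i) Laplace vectors are accessible.* Except with probability $2nT^{-a'}$, every coordinate of a uniform vector is at least $T^{-a'}$ away from 0 and 1. Near such values, the quantile function is $2T^{a'}$-Lipschitz. Hence $O(\log T)$ digits per coordinate suffice. The same holds for $\alpha+i\beta \pmod 1$, since $i\le N$.

*(ii) Gradient samples are accessible.* We use finite differences at a random point, as in [16]. For $X=y+\sigma\xi$, convexity gives, almost surely,
$$0\le\frac{\varphi(X+\eta\mathbf e_j)-\varphi(X)}{\eta}-\partial_j\varphi(X)\le\partial_j\varphi(X+\eta\mathbf e_j)-\partial_j\varphi(X).$$
By (7), the right-hand side has mean at most $\eta/\sigma$. Errors of size $\nu$ in the point and in the values change the quotient by at most $4\nu/\eta$. Choose $\eta$ by Markov's inequality, and then choose $\nu$.

*(iii) Bounded means are accessible.* If samples of a random vector of norm at most 1 are accessible, then so is its mean. We keep a running average of $T^{O(1)}$ independent samples and apply Chebyshev's inequality and a union bound.

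*(iv) Minimizers are accessible.* Consider an $m$-strongly convex function with an accessible $L$-Lipschitz gradient and minimizer $x^\circ$. A gradient step with step size $1/L$ and gradient error at most $\tau$, including rounding, satisfies
$$\|x^+-x^\circ\|\le(1-m/L)\|x-x^\circ\|+\tau/L .$$
Hence $x^\circ$ is accessible if $L$, $1/m$, and the norms of $x^\circ$ and the starting point are $T^{O(1)}$.

By (ii) and (iii), $\nabla p$ is accessible. By (iv), so is $y(x)$ for $\|x\|\le T^{O(1)}$. The map $y(\cdot)$ is 1-Lipschitz, so (i), (8), and (iii) make $\nabla E$ accessible. Then (iv) applies to $c^\circ$. Given $c$, the point $Y$ and each $G_i$ are accessible, the latter through (16). A union bound over $i\le N$ gives (13). This chain has fixed length, so all the constants are absolute.

Finally, selecting $\mathcal I$ takes $N$ applications of Lemma 3.1 to short data, and finding $s$ takes one evaluation. ∎

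### 3.4. Worst-case guarantee

**Theorem 3.4.** *Under assumption (1), Algorithm 1 returns a point $x$ with $F(x)-F^*\le\varepsilon$ with probability at least $0.99$. It uses $O(n\ell)$ bits of memory and*
$$2^{O\left(\sqrt{\ell\log(2n\ell)}\right)}$$
*oracle calls and computation steps, where $\ell=\log(2n\Delta/\varepsilon)$. In particular, for every $\delta\in(0,1]$, the number of calls and steps is $O_\delta\big(n^{O(1/\delta)}(\Delta/\varepsilon)^{\delta}\big)$.*

*Proof.* Condition on the success of the earlier stages. The vectors $\zeta,\alpha,\beta$ are drawn after $c$ is computed, so Theorem 2.3 and Lemma 2.4 apply to this $c$. Together with Lemma 3.3, they show that the hypotheses of Proposition 2.5 fail with probability at most $4/T$.

All stages therefore succeed with probability at least $1-4K/T\ge0.99$. In that case the output has error at most $T^{-K}\le2^{-\ell}\le\varepsilon$. An unsuccessful run is stopped if it exceeds the stated resources.

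By (14), each record takes $O(n\log T)$ bits. With Lemmas 3.2 and 3.3, the total memory is $O(n(K+1)\log T)=O(n\ell)$. The total time is $T^{O(1)}(2n\ell)^{O(K+1)}$. By the choice of $T$, both factors are $2^{O(\sqrt{\ell\log(2n\ell)})}$.

For the last claim, use
$$C\sqrt{\ell\log(2n\ell)}\le\frac{\delta\ell}{2}+\frac{C^2}{2\delta}\log(2n\ell)$$
and $\ell^{C^2/(2\delta)}=O_\delta(2^{\delta\ell/2})$. ∎

The memory bound cannot be improved at high accuracy, as observed in [6]. Let $v$ range over a maximal $3\varepsilon$-separated subset of $\mathbb B$. This gives at least $(3\varepsilon)^{-n}$ functions $\|x-v\|$, no two of which share an $\varepsilon$-optimal point. The output alone therefore needs $n\log(1/(3\varepsilon))$ bits. For $\varepsilon\le\min\{1/n,1/6\}$, this matches Theorem 3.4 up to a constant factor.

## 4. Composite and constrained forms

### 4.1. Composite objectives

Consider the problem class of [2, 3]. The objective is $f+\Psi$, where $f$ is convex with $L_f$-Lipschitz gradient and $\Psi$ is proper, convex, and lower semicontinuous. The oracle functions are $f$, $\nabla f$, $\Psi$, and $\operatorname{prox}_{\tau\Psi}$. We assume that $L_f$ and a bound $R\ge\|x_0-x^*\|$ are known. The starting point may be infeasible, and the domain of $\Psi$ may have empty interior.

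**Corollary 4.1.** *Let $\varepsilon\le L_fR^2$ and $\delta\in(0,1]$. With probability at least $0.99$, an $\varepsilon$-optimal point of $f+\Psi$ can be found using*
$$O_\delta\big(n^{O(1/\delta)}(L_fR^2/\varepsilon)^{\delta}\big)$$
*oracle calls. The memory is $O(n\log(2nL_fR^2/\varepsilon))$ bits, apart from a constant number of vectors that hold $x_0$ and the current exact oracle answers.*

*Proof.* Put $v=\nabla f(x_0)$ and $\tau=\varepsilon/(2L_f^2R^2)\le1/(2L_f)$. Let $\tilde f=f-\langle v,\cdot\rangle$ and $\tilde\Psi=\Psi+\langle v,\cdot\rangle$. On $x_0+R\mathbb B$, define
$$F(x)=\tilde f(x)+\min_z\Big\{\tilde\Psi(z)+\frac{\|z-x\|^2}{2\tau}\Big\},$$
and let $F=\infty$ elsewhere. This function is convex. The inner minimizer is $z(x)=\operatorname{prox}_{\tau\Psi}(x-\tau v)$, so a value of $F$ takes $O(1)$ oracle calls.

On the ball, $\|\nabla\tilde f\|\le L_fR$. Since $-\nabla\tilde f(x^*)\in\partial\tilde\Psi(x^*)$, the gradient of the envelope term at $x^*$ has norm at most $L_fR$. That gradient is $1/\tau$-Lipschitz. Hence $F$ is $3R/\tau$-Lipschitz on the ball, and (1) holds for $F$ with $\Delta=6R^2/\tau$.

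For $x$ in the ball and any $z$,
$$\tilde f(z)\le\tilde f(x)+L_fR\|z-x\|+\frac{L_f}2\|z-x\|^2\le\tilde f(x)+\frac\varepsilon2+\frac{\|z-x\|^2}{2\tau}.$$
Thus $(f+\Psi)(z(x))\le F(x)+\varepsilon/2$. Also, $\min F\le(f+\Psi)(x^*)$. Apply Theorem 3.4 with accuracy $\varepsilon/2$, noting that $2\Delta/\varepsilon=24(L_fR^2/\varepsilon)^2$, and return $z(x)$. ∎

If the objective is $\mu$-strongly convex with $0<\mu\le L_f$, the choice $\varepsilon=\mu R^2/8$ halves the distance bound $R$. This takes $O_\delta(n^{O(1/\delta)}(L_f/\mu)^\delta)$ calls, in place of the $O(\sqrt{L_f/\mu})$ of accelerated methods.

### 4.2. Convex bodies

**Corollary 4.2.** *Let $\mathcal K$ be a closed convex set given by a membership oracle, with $r\mathbb B\subseteq\mathcal K\subseteq R\mathbb B$. Let $\|a\|\le1$ and $\varepsilon\le R$. Then $\langle a,x\rangle$ can be minimized over $\mathcal K$ to accuracy $\varepsilon$ within the bounds of Theorem 3.4, with $\ell=O(\log(2nR^2/(r\varepsilon)))$.*

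*Proof.* Let $\gamma$ be the gauge of $\mathcal K$, and set $F(x)=\langle a,x\rangle+R\max\{\gamma(x)-1,0\}$. Given $x$ and $b$, put $t=1+(b-\langle a,x\rangle)/R$. Then $F(x)\le b$ exactly when $t\ge1$ and $x/t\in\mathcal K$, which takes one membership call.

In that case, $\langle a,x/t\rangle\le\langle a,x\rangle+R(t-1)=b$. Hence $F$ has the same minimum as the original problem, and (1) holds with $\Delta=3R^2/r$. Apply Theorem 3.4 with accuracy $\varepsilon/2$. Find $b\in[F(x),F(x)+\varepsilon/2]$ by bisection and return $x/t$. ∎

## 5. Discussion

Table 1 compares Algorithm 1 with the earlier methods. Its cost is at least polynomial in $n$, so it is consistent with the classical lower bounds [4] and with the superlinear bounds of [7, 8, 9].

**Table 1.** Memory and oracle calls, up to constants, for normalized problems.

| Method | Objective | Memory | Oracle calls |
|---|---|---|---|
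| Subgradient method | Lipschitz | $n\ell$ bits | $\varepsilon^{-2}$ |
| FGM, FISTA, ACGM [1, 2, 3] | smooth or composite | $O(1)$ vectors | $\varepsilon^{-1/2}$ |
| Cutting planes [5] | Lipschitz | $n^2\ell$ bits | $n\ell$ |
| Recursive cutting planes [11] | Lipschitz | $n^2\ell/p$ bits | $(O(n\ell/p))^p$ |
| Algorithm 1 | Lipschitz or composite | $n\ell$ bits | $2^{O(\sqrt{\ell\log(2n\ell)})}$ |

Trading storage for recursive recomputation is also the principle behind [11], where the recursion is over blocks of coordinates. Here it is over scales of accuracy. Theorem 2.3 is what makes this worthwhile: each level gains a factor $T$ in accuracy, yet multiplies the cost of later evaluations by only $(2n\ell)^{O(1)}$.

The construction needs a fixed convex function that can be queried again and then returns the same answers. The separation oracle in [12] supplies no such function. Corollary 4.2 shows that a membership oracle together with an interior ball does.

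The result concerns worst-case complexity. We have not optimized the exponents, and they are far too large for practical use. The method is also randomized and assumes an exact oracle. Finally, we do not settle whether nearly linear memory allows a number of calls polynomial in $n$ and $\log(1/\varepsilon)$. Theorem 3.4 shows that no lower bound for that problem can exceed $2^{O(\sqrt{\ell\log(2n\ell)})}$.
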